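\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\C}{\mathcal C}
\newcommand{\Cmax}{\mathcal C_{\max}}
\newcommand{\G}{\mathcal G}
\newcommand{\U}{\mathcal U}
\newcommand{\B}{\mathcal B}
\newcommand{\Ov}{\mathcal O}
\newcommand{\Ev}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\conn}{\leftrightarrow}
\newcommand{\one}{\mathbf 1}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\begin{center}
{\LARGE\bf Random graph asymptotics on high-dimensional tori:\\[2mm]
optimal tail bounds and the giant cluster}\\[4mm]
{\small (Claude. Autonomous unpublished manuscript)}
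\end{center}

\begin{quote}\small
{\bf Abstract:} We study the largest cluster of bond percolation on a
high-dimensional torus with $V$ vertices. At the critical point $p_c$ of
$\Z^d$, we show that its size exceeds $\omega V^{2/3}$ with probability
$\exp(-\Theta(\omega^3))$ and falls below $\omega^{-1}V^{2/3}$ with probability
$\exp(-\Theta(\omega^{3/2}))$, for all $\omega\ge1$ for which these events are
possible. At $p=p_c+\eps$, for every $V^{-1/3}\ll\eps\ll1$, the largest cluster
has $(1+o(1))\theta(p)V$ vertices and all others have $o(V^{2/3})$. The proof also
bounds the tail of the finite clusters of slightly supercritical percolation on
$\Z^d$, and shows that the truncated susceptibility is of order $1/\eps$.
\end{quote}

\section{Introduction}
\subsection{The model}
In bond percolation with parameter $p$, the edges of a graph are open
independently with probability $p$. We write $x\conn y$ if an open path joins $x$
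to $y$, and $\C(x)=\{y: x\conn y\}$ for the cluster of $x$. We abbreviate
$\C=\C(0)$.

\paragraph{Bond percolation on $\Z^d$.}
We treat the nearest-neighbor model ($L=1$) and the spread-out model of range $L$.
The degree is $\Omega$, the supremum norm is $|x|$, and $\jb x=\max(|x|,1)$. Let
$p_c$ be the critical value, and put
\[
\tau_{\Z,p}(x)=\P_{\Z,p}(0\conn x),\qquad \chi_\Z(p)=\E_{\Z,p}|\C|,\qquad
\theta(p)=\P_{\Z,p}(|\C|=\infty).
\]
The letters $c,C$ denote positive constants that depend on $d$ and $L$ and may
change from line to line. We write $f\asymp g$ when $cg\le f\le Cg$.

\paragraph{Bond percolation on the torus.}
Let $\T=(\Z/r\Z)^d$, $r\ge 2L+1$, carry the edges inherited from $\Z^d$, and let
$V=r^d$. Torus quantities have the subscript $\T$ or no subscript. The clusters,
in order of decreasing size, are $\Cmax=\C_{(1)},\C_{(2)},\dots$

\paragraph{High dimensions.}
Throughout the paper we assume that
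\begin{equation}\label{T}
d>6\qquad\text{and}\qquad \tau_{\Z,p_c}(x)\asymp\jb x^{2-d}.
\end{equation}
This is known for the nearest-neighbor model with $d\ge11$ \cite{FH,Hara}, and for
the spread-out model with $d>6$ and $L$ large \cite{HHS}.

\subsection{The largest clusters on high-dimensional tori}
Heydenreich and van der Hofstad \cite[Theorem 1.1]{HH2} proved that $|\Cmax|$ has
order $V^{2/3}$ at $p_c$. They bound the probability of
$|\Cmax|<\omega^{-1}V^{2/3}$ by $C/\omega$, and that of $|\Cmax|>\omega V^{2/3}$ by
$C\omega^{-3/2}e^{-c\omega}$. Our first result finds the true decay of both tails.

\begin{theorem}[Optimal tails of the largest critical cluster]\label{thm1}
For all $r$,
\begin{align}
c\,e^{-C\omega^{3}}&\le\P_{\T,p_c}\big(|\Cmax|\ge\omega V^{2/3}\big)
\le Ce^{-c\omega^{3}}, &&1\le\omega\le V^{1/3},\label{up}\\
c\,e^{-C\omega^{3/2}}&\le\P_{\T,p_c}\big(|\Cmax|\le\omega^{-1}V^{2/3}\big)
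\le Ce^{-c\omega^{3/2}}, &&1\le\omega\le V^{2/3}.\label{low}
\end{align}
The bounds \eqref{low} also hold for $\C_{(i)}$, with constants depending on $i$.
\end{theorem}

The lower bound in \eqref{up} rests on a description of the whole slightly
supercritical phase, which is our second result.

\begin{theorem}[The giant cluster above the critical window]\label{thm2}
Let $p=p_c+\eps$, where $\eps\to0$ and $N=\eps^3V\to\infty$. Then
\begin{equation}\label{lln}
\frac{|\Cmax|}{\theta(p)V}\longrightarrow1\qquad\text{in probability.}
\end{equation}
For each fixed $i\ge2$, with probability tending to one,
\begin{equation}\label{second}
c\,\eps^{-2}\log N\le|\C_{(i)}|\le
C\eps^{-2}\log N\,\big(1+\eps^{(d-6)/2}\log N\big)^{1/(d-1)}.
\end{equation}
\end{theorem}

Thus $|\Cmax|$ has order $\eps V$ and $|\C_{(2)}|=o(V^{2/3})$ in the whole range.
The two sides of \eqref{second} match when $\eps^{(d-6)/2}\log N$ is bounded.
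Letting $r\to\infty$ in the proof gives a result on the infinite lattice. Put
\[
\phi_\eps(n)=\min\big\{\eps^2n,\ \eps^{-(d-6)/(2d)}(\eps^2n)^{(d-1)/d}\big\}.
\]
The first term is the smaller one when $n\le\eps^{1-d/2}$.

\begin{theorem}[Finite supercritical clusters on $\Z^d$]\label{thm3}
For all sufficiently small $\eps>0$ and all $n\ge1$,
\begin{equation}\label{finite}
c\,n^{-1/2}e^{-C\eps^2n}\le\P_{\Z,p_c+\eps}(n\le|\C|<\infty)
\le Cn^{-1/2}e^{-c\phi_\eps(n)}.
\end{equation}
In particular, $\E_{\Z,p_c+\eps}\big[|\C|;\,|\C|<\infty\big]\asymp1/\eps$.
\end{theorem}

\subsection{Discussion and open problems}

\paragraph{Inside the critical window.}
The order $V^{2/3}$ was conjectured by Aizenman \cite{Aiz} and established in
\cite{B1,B2,HH1,HH2}. Blanc-Renaudie and Nachmias \cite{BN} have since proved that
the rescaled cluster sizes converge to the limit found by Aldous \cite{Ald} for
the Erd\H os--R\'enyi graph. That theorem identifies the probabilities in
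Theorem~\ref{thm1} when $\omega$ is fixed and $r\to\infty$, but does not control
them uniformly in $\omega$ and $r$. The exponents $3$ and $3/2$ are those found by
Pittel \cite{Pit} for the Erd\H os--R\'enyi graph; see also \cite{DA}.

\paragraph{Above the critical window.}
Borgs et al.\ \cite{B1,B2} proved the upper bound $|\Cmax|=O(\eps V)$. On the
hypercube, van der Hofstad and Nachmias \cite{HN} proved the law of large numbers.
On the torus, \cite{BN} gives the asymptotics of the largest clusters when
$N\to\infty$ sufficiently slowly, and leaves the full range as an open problem. It
also announces work of Blanc-Renaudie on their order of magnitude for
$\eps\ll(\log V)^{-C}$. Theorem~\ref{thm2} solves the problem for $\Cmax$.

On $\Z^d$, Gu, Hutchcroft and Li \cite{GHL} developed a renormalization at the
correlation length for $d\ge9$, and found the order of the diffusivity and of the
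time constant. They note that the behavior of large finite clusters remains open.
For nonamenable graphs, and for predictions on $\Z^d$, see \cite{Hslight}.

\paragraph{The method.}
We show that most of a supercritical cluster is spread thinly enough to have
capacity comparable to its size. Many boundary edges of such a cluster lead to
large clusters outside it, and it is exponentially unlikely that all these edges
are closed. This rules out clusters of intermediate size. It also forces a cluster
that is dense in one region to be dense in the neighboring regions, and to absorb
the other large clusters.

The last step uses the cluster repulsion argument of Hutchcroft \cite{Htrans}, in
the form used by Diskin et al.\ \cite{DERST}; see also Pete \cite{Pete}. Our sparse
sets are a variant of the regular points of Kozma and Nachmias \cite{KN}.
Lemma~\ref{lem:mom} is close in spirit to arguments in \cite{Hpower,Kiss}, and
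Lemma~\ref{lem:change} is a form of the entropy comparison in \cite{DM}.

\paragraph{Open problems.}
We expect the upper bounds in \eqref{second} and \eqref{finite} to be sharp
everywhere. We do not prove matching lower bounds when
$\eps^{(d-6)/2}\log N\to\infty$ or $n\gg\eps^{1-d/2}$. We also do not identify the
constants in the exponents of Theorem~\ref{thm1}, or the constant in
\eqref{second}.

\section{Preliminary estimates}
We use the Harris and BK inequalities freely, and we ignore rounding where it only
affects constants. The following theorem collects the results that we quote.

\begin{theorem}[Known results in high dimensions]\label{thm:known}
Let $0<\eta\le p_c$ and $q=p_c-\eta$.
\begin{enumerate}
\item[(i)] {\rm\cite{AN,BA}} $\chi_\Z(q)\asymp1/\eta$,\quad
$\P_{\Z,p_c}(|\C|\ge n)\asymp n^{-1/2}$,\quad and\quad $\theta(p_c+\eps)\asymp\eps$.
\item[(ii)] {\rm\cite[Theorem 1.1]{HMS}}
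$\tau_{\Z,q}(x)\le C\jb x^{2-d}e^{-c\sqrt\eta\,|x|}$.
\item[(iii)] {\rm\cite[Theorem 1.3]{HMS}} There are $A_1,A_2,M>0$ such that
$\tau_{\T,q}(x)\ge\tau_{\Z,q}(x)+c\chi_\Z(q)/V$ whenever
$A_2V^{-1/3}\le\eta\le A_1r^{-2}$ and $x\in[-r/2,r/2)^d$, $|x|>M$.
\item[(iv)] {\rm\cite[Section 5]{HH1}, \cite[Section 2]{HH2}}
\[
\chi_\T(q)\ge\chi_\Z(q)\Big(1-\big(\tfrac12+q\Omega^2\chi_\Z(q)\big)
\sum_{u\ne0}(\tau_{\Z,q}*\tau_{\Z,q})(ru)\Big).
\]
\item[(v)] {\rm\cite{AN}} On $\Z^d$ and on $\T$ one has the tree-graph bounds
$\P(x\conn y\conn z)\le\sum_v\tau(v-x)\tau(v-y)\tau(v-z)$ and
$\E|\C|^k\le(2k-3)!!\,\chi^{2k-1}$.
\end{enumerate}
\end{theorem}

\noindent
(In \cite{HMS} the range is measured in $\ell^1$. The choice of norm plays no role
in the proofs.)

We also use the standard coupling of the two models \cite[Proposition 2.1]{HH1}.
Explore the torus cluster of $0$ edge by edge, and lift each examined edge to
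$\Z^d$ along the exploration tree. Then finish the exploration on $\Z^d$ with fresh
Bernoulli variables. This gives
\begin{equation}\label{unfold}
|\C_\T|\le|\C_\Z|,\qquad \tau_{\T,p}(x)\le\sum_{u\in\Z^d}\tau_{\Z,p}(x+ru).
\end{equation}
By (ii), $(\tau_{\Z,q}*\tau_{\Z,q})(x)\le C\jb x^{4-d}e^{-c\sqrt\eta|x|}$. The sum
of this over the points $x+ru$, $u\neq0$, is at most $C\eta^{-2}/V$ when
$|x|\le r/2$. With \eqref{unfold} and (iv) we get
\begin{equation}\label{bubble}
(\tau_{\T,q}*\tau_{\T,q})(x)\le C\jb x^{4-d}+\frac{C}{\eta^2V},\qquad
\chi_\Z(q)-\chi_\T(q)\le\frac C{\eta^4V}.
\end{equation}

A \emph{ghost set of intensity} $h(\cdot)$ is an independent random set $\G$ that
contains each vertex $z$ independently with probability $1-e^{-h(z)}$. For a
function $h$ and a set $D$ we write $h(D)=\sum_{z\in D}h(z)$. To couple different
parameters we give the edges independent uniform labels $U_e\in[0,1]$. An edge is
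\emph{$p$-open} if $U_e\le p$, and $\C_p(x)$ is the \emph{$p$-cluster} of $x$.

\begin{lemma}[Cluster sizes]
There is a constant $K$ such that, on $\Z^d$ and on $\T$,
\begin{align}
\E_{p_c-\eta}\big[|\C|e^{c\eta^2|\C|}\big]&\le C/\eta,\label{expmom}\\
\P_{p_c+\eps}(|\C|\ge n)&\le C(n^{-1/2}+\eps)\qquad(\eps\ge0),\label{tail}\\
\P_{p_c}(n\le|\C|\le Kn)&\ge cn^{-1/2}\qquad(1\le n\le cV^{2/3}\text{ on }\T).
\label{window}
\end{align}
\end{lemma}

\begin{proof}
The bound \eqref{expmom} follows from (i) and (v). For \eqref{tail}, take a ghost
set of intensity $1/n$ and let $g(p)=\P_p(0\conn\G)$. Then $g(p_c)\le Cn^{-1/2}$.
If $\C_p(0)$ meets $\G$ but $\C_{p_c}(0)$ does not, then some boundary edge of
$\C_{p_c}(0)$ is $p$-open and is connected to $\G$ outside $\C_{p_c}(0)$. Hence,
for $p=p_c+\eps$,
\[
g(p)\le g(p_c)+C\eps\,\E_{p_c}\big[|\C|e^{-|\C|/n}\big]g(p)
\le Cn^{-1/2}+C\eps\sqrt n\,g(p).
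\]
This proves \eqref{tail} for $n\le c\eps^{-2}$, and monotonicity in $n$ does the
rest. Finally, if $\eta^3V$ is large, then \eqref{bubble}, (v) and Cauchy--Schwarz
give
\[
c/\eta\le\E_{p_c-\eta}|\C|\le C\sqrt n+\big(C\eta^{-3}\,\P_{p_c}(|\C|\ge n)\big)^{1/2}.
\]
Take $\eta$ to be a small multiple of $n^{-1/2}$. Then
$\P_{p_c}(|\C|\ge n)\ge cn^{-1/2}$, and \eqref{window} follows from \eqref{tail}.
\end{proof}

\begin{lemma}[A lower bound on the two-point function]\label{lem:tau}
There is $c_*>0$ such that the following holds when $\eta$ is small and $\eta^3V$
is large. If $R=\min(r,\lfloor c_*\eta^{-1/2}\rfloor)$ and $|x|\le4R$, then
$\tau_{\T,p_c-\eta}(x)\ge c/(\eta R^d)$.
\end{lemma}

\begin{proof}
The claim is trivial for $|x|\le M$. If $\eta\le A_1r^{-2}$, then $R\asymp r$ and
(iii) applies. Otherwise put $q'=p_c-A_1r^{-2}$. On either graph, Russo's formula
and BK give $\tau_{p'}-\tau_p\le C(p'-p)\,\tau_{p'}*\tau_{p'}$ for
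$p_c/2\le p\le p'$. Use this on $\T$ between $p_c-\eta$ and $q'$, then (iii) at
$q'$, and then the same inequality on $\Z^d$ between $q'$ and $p_c$. By
\eqref{T} and \eqref{bubble} we obtain
\[
\tau_{\T,p_c-\eta}(x)\ge c\jb x^{2-d}-C\eta\jb x^{4-d}.
\]
For $c_*$ small this is at least $cR^{2-d}$. In the present case $R^2\asymp1/\eta$.
\end{proof}

Let $Z_{\ge n}$ be the number of vertices of $\T$ in clusters of size at least $n$.

\begin{lemma}[Moments of $Z_{\ge n}$]\label{lem:mom}
Let $n\in\mathbb N$, $w:\T\to[0,1]$ and $Z=\sum_zw(z)\one\{|\C(z)|\ge n\}$. For
every $p$,
\[
\operatorname{Var}Z\le\Omega n\,\E Z,\qquad
\P(Z\ge u)\le e^{-u/(2\Omega n)}\quad\text{for }u\ge2e\,\E Z.
\]
\end{lemma}

\begin{proof}
A tree with degrees at most $\Omega$ and more than $\Omega n$ vertices has an edge
that splits it into two parts of size at least $n$. So each cluster of size at
least $n$ can be partitioned into open trees with sizes in $[n,\Omega n]$. The
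total $w$-weight of the $j$-tuples of vertices lying in $j$ distinct such trees is
at least $\prod_{i=0}^{j-1}(Z-i\Omega n)_+$. For each such tuple the events
$\{|\C(z_i)|\ge n\}$ occur disjointly. By BK,
\[
\E\prod_{i=0}^{j-1}(Z-i\Omega n)_+\le(\E Z)^j.
\]
The case $j=2$ bounds the variance. For $j=\lceil u/(2\Omega n)\rceil$, Markov's
inequality gives $\P(Z\ge u)\le(2\E Z/u)^j$.
\end{proof}

\begin{lemma}[Change of parameter]\label{lem:change}
Let $p\pm\eps\in[p_c/2,(1+p_c)/2]$. If an event $E$ is decided by an algorithm
that examines at most $k$ independent Bernoulli variables, then
$\P_p(E)^2\le e^{C\eps^2k}\,\P_{p-\eps}(E)\,\P_{p+\eps}(E)$.
\end{lemma}

\begin{proof}
We have $p^2\le e^{C\eps^2}(p-\eps)(p+\eps)$, and likewise for $1-p$. So the
inequality holds for each single run of the algorithm. Take square roots, sum over
the runs in $E$, and apply Cauchy--Schwarz.
\end{proof}

\begin{lemma}[Comparison with $\theta$]\label{lem:theta}
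Fix $K\ge1$. If $\eps\to0$, $N=\eps^3V\to\infty$ and $p_c\le p\le p_c+2\eps$, then
$\P_{\T,p}(|\C|\ge K\eps^{-2})\ge\theta(p)-o(\eps)$.
\end{lemma}

\begin{proof}
In the coupling, the event $E_n=\{|\C_\T|<n\le|\C_\Z|\}$ is decided by at most
$2\Omega n$ variables. Put $q=p_c-\eps$. By \eqref{bubble},
$\sum_n\P_q(E_n)\le C/(\eps N)$, so some $n\in[K\eps^{-2},2K\eps^{-2}]$ has
$\P_q(E_n)\le C\eps/N$. Also $\P_{2p-q}(E_n)\le C\eps$ by \eqref{tail}.
Lemma~\ref{lem:change} now gives $\P_p(E_n)\le Ce^{CK}\eps N^{-1/2}$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}
The lower bound in \eqref{up} uses Theorem~\ref{thm2}, whose proof does not depend
on this section.

\begin{proof}[Proof of \eqref{up}]
Put $k=\omega V^{2/3}$. For the upper bound we may assume that $\omega$ is large.
Take $n=\lceil C_1V^2/k^2\rceil$, with $C_1$ so large that $2e\,\E Z_{\ge n}\le k$;
this is possible by \eqref{tail}. Since $n\le k$, Lemma~\ref{lem:mom} gives
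\[
\P(|\Cmax|\ge k)\le\P(Z_{\ge n}\ge k)\le e^{-ck^3/V^2}=e^{-c\omega^3}.
\]

For the lower bound, Theorem~\ref{thm2} provides $c_1>0$ such that
$\P_{p_c+\eps}(|\Cmax|\ge c_1\eps V)\ge\frac12$ whenever $\eps$ is small and
$\eps^3V$ is large. If $C\le\omega\le cV^{1/3}$, we may take $\eps=k/(c_1V)$. Then
$\P_{p_c+\eps}(|\C|\ge k)\ge k/(2V)$, while
$\P_{p_c+2\eps}(|\C|\ge k)\le Ck/V$ by \eqref{tail}. Lemma~\ref{lem:change} yields
$\E_{p_c}Z_{\ge k}\ge ck\,e^{-C\omega^3}$. By Lemma~\ref{lem:mom} and the second
moment method,
\[
\P_{p_c}(|\Cmax|\ge k)\ge\frac{\E Z_{\ge k}}{\Omega k+\E Z_{\ge k}}
\ge c\,e^{-C\omega^3}.
\]
For larger $\omega$, open a spanning tree, which has probability at least $p_c^V$.
Smaller $\omega$ follow by monotonicity.
\end{proof}

\begin{proof}[Proof of the upper bound in \eqref{low}]
We may assume that $\omega$ is large. Put $n=2\omega^{-1}V^{2/3}$, $Z=Z_{\ge n}$
and $f(\lambda)=\E e^{-\lambda Z}$. Let $\pi(D)$ be the probability that the set
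$D$ is a cluster. Given this event, the rest is percolation on $\T\setminus D$,
and deleting $D$ can only decrease $Z$. Therefore, as in the proof of Janson's
inequality,
\[
-f'(\lambda)=\E[Ze^{-\lambda Z}]\ge f(\lambda)\sum_{|D|\ge n}\pi(D)|D|e^{-\lambda|D|}.
\]
Integration gives $f(1/n)\le e^{-\nu/2}$, where $\nu=\sum_{|D|\ge n}\pi(D)$. So
$\P(Z\le\nu n/4)\le e^{-\nu/4}$. By \eqref{window},
$\nu\ge cVn^{-3/2}\ge c\omega^{3/2}$. If $|\C_{(i)}|<n$, then $Z\le i|\Cmax|$. Hence
\[
\P(|\C_{(i)}|<n)\le e^{-c\omega^{3/2}}+\P\big(|\Cmax|\ge c\omega^{1/2}V^{2/3}/i\big),
\]
and the upper bound in \eqref{up} completes the proof.
\end{proof}

\begin{proof}[Proof of the lower bound in \eqref{low}]
It suffices to treat $\Cmax$. Closing all edges has probability $e^{-CV}$, which
settles the case where $\omega^{-1}V^{2/3}$ is bounded. It remains to find a
constant $K$ such that, for all large $n$,
\begin{equation}\label{goal}
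\P_{p_c}(|\Cmax|\le Kn)\ge\exp(-CVn^{-3/2}).
\end{equation}
Put $q_0=p_c$, $q_j=(p_c-2^jn^{-1/2})_+$ for $j\ge1$, and $n_j=3^{-j}n$. Let $J$ be
the first index with $q_J=0$. Then $n_J\ge1$ for large $n$. For $H\subset\T$ define
\[
Y(H)=\sum_{j=0}^{J-1}\frac1{n_j}\,
\#\{z\in H:\text{the $q_j$-cluster of $z$ in $H$ has size at least }n_j\}.
\]
By \eqref{expmom} and \eqref{tail},
$\E Y(\T)\le CVn^{-3/2}\sum_j(9/2)^je^{-c(4/3)^j}\le CVn^{-3/2}$.

Let $x\in H$, and let $D$ be the $p_c$-cluster of $x$ in $H$. We claim that, for a
suitable $K$,
\begin{equation}\label{hered}
\P(|D|>Kn)\le\P\big(|D|\le Kn,\ Y(D)\ge1\big).
\end{equation}
Explore $D$ as follows. An edge from an explored to an unexplored vertex has
\emph{level} $j$ if all we know is that $U_e>q_j$; new edges have level $J$. At
each step choose such an edge of maximal level $j\ge1$, and ask whether
$U_e\le q_{j-1}$. If so, its outer endpoint becomes explored. If not, its level
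drops by one.

For $1\le j\le J$, let $T_j$ consist of the vertices found at or after the latest
question about an edge of level less than $j$. If there has been no such question,
let $T_j$ be the whole explored set. Then $T_j$ is connected by $q_{j-1}$-open
edges, and it contains the inner endpoint of every edge of level at least $j$.
Stop as soon as $|T_j|\ge n_{j-1}$ for some $j$.

If we never stop, then $|D|<n$. If we stop, then $Y(D)\ge1$ and
$|T_j|\le2n_{j-1}$ for all $j$. In that case the conditional expected number of
$p_c$-open edges leaving the explored set is at most
$C\sum_jn_{j-1}2^jn^{-1/2}\le C\sqrt n$. Since
$\E_{p_c}\min(|\C|,Kn)\le C\sqrt{Kn}$, Markov's inequality bounds the conditional
probability of $|D|>Kn$ by $C/\sqrt K$. This is at most $\frac12$ for large $K$,
which proves \eqref{hered}.

Let $F(H)$ be the probability that all $p_c$-clusters in $H$ have size at most
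$Kn$. We show by induction on $|H|$ that $-\log F(H)\le\E Y(H)$; this gives
\eqref{goal}. Let $E=\{|D|\le Kn\}$. By \eqref{hered},
\[
-\log\P(E)\le\P(E^c)/\P(E)\le\E[Y(D)\mid E].
\]
Moreover, $F(H)=\P(E)\,\E[F(H\setminus D)\mid E]$. Jensen's inequality and the
induction hypothesis give
\[
-\log F(H)\le\E[Y(D)+Y(H\setminus D)\mid E]=\E[Y(H)\mid E]\le\E Y(H).
\]
The last step is the Harris inequality: $E$ is increasing in the labels and $Y(H)$
is decreasing.
\end{proof}

\section{Sparse sets and cluster repulsion}\label{sec4}
In this section and the next, $\eps$ is sufficiently small and $N=\eps^3V$ is
sufficiently large. We put
\[
p_1=p_c+\eps,\qquad p_2=p_c+2\eps,\qquad W=\{z:|\C_{p_2}(z)|\ge\eps^{-2}\}.
\]
By \eqref{tail} and Lemma~\ref{lem:mom}, there is a constant $\Gamma$ such that
\begin{equation}\label{ld}
\P(w(W)\ge u)\le e^{-c\eps^2u}\qquad\text{for all }w:\T\to[0,1]\text{ and }
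u\ge\Gamma\eps\,w(\T).
\end{equation}

We use three further constants, chosen in this order: a small $\gamma$
(Lemma~\ref{lem:grow}), a large $\Lambda$ (Corollary~\ref{cor:reg}), and
$\kappa=\min(c_*^2,\gamma^{2/(d+2)}/\Lambda)$. The constants in the displayed
estimates inside the proofs of Lemmas~\ref{lem:reg} and \ref{lem:grow} do not
depend on these three. Set
\begin{gather*}
\eta=\kappa\eps,\qquad q=p_c-\eta,\qquad \ell=\eps^{-3/d},\qquad
R_0=\min(r,\lfloor\eps^{-1/2}\rfloor),\\
R=\min(r,\lfloor c_*\eta^{-1/2}\rfloor),\qquad N_0=\eps^3R_0^d,\qquad
m=\lceil\gamma\eps R^d\rceil.
\end{gather*}
Then $N_0\asymp\min(N,\eps^{3-d/2})$ is large, $\ell\le R_0/10$, and
$\eps^2m\asymp N_0$.

Cut $\Z/r\Z$ into intervals with lengths in $[R,2R]$, and cut these into intervals
with lengths in $[R_0,2R_0]$. The products of the former are \emph{blocks}, and
those of the latter are \emph{cells}. Two blocks are \emph{adjacent} if they touch,
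possibly at a corner. A cell $P$ is \emph{overfull} if $|W\cap P|>\Gamma\eps|P|$.
We write $\Ov$ for the union of the overfull cells.

Let $B(y,s)$ be the ball of radius $s$ in the supremum norm. A set $S$ is
\emph{sparse} if, for every cell $P$, every $y$ and every $1\le s\le\ell$,
\begin{equation}\label{sparse}
|S\cap P\cap B(y,s)|\le\Lambda s^{2d/3}\qquad\text{and}\qquad
|S\cap P|\le\Gamma\eps|P|.
\end{equation}
A sparse set is \emph{thin} if it has at most $m$ points in each block. A set $A$
is \emph{rich} in a block $Q$ if $A\cap Q$ contains a sparse set of $m$ points.

We regard the torus two-point function $\tau_p$ as a convolution operator. For
$X\subset\T$, let $f_X(s)$ be the largest number of points of the periodic lift of
$X$ in a ball of radius $s$. By \eqref{unfold} and Theorem~\ref{thm:known}(ii), for
any $t\in(0,p_c)$,
\begin{equation}\label{pot}
\|\tau_{p_c-t}\one_X\|_\infty\le C\sum_{s=1,2,4,\dots}s^{2-d}e^{-c\sqrt t\,s}f_X(s).
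\end{equation}
A sparse set has $f_S(s)\le C\Lambda(s^{2d/3}+\eps s^d)$, by covering with balls of
radius $\ell$. Since $2d/3<d-2$, it follows that $\|\tau_q\one_S\|_\infty\le C$.

We also record an elementary bound. Let $p\le p_2$, and suppose that
$\E e^Y\le1+C\eps$ and $Y\ge-\eps^2|\C_p(x)|$. By \eqref{tail},
$\E(1-e^Y)_+\le\E\min(1,\eps^2|\C_p(x)|)\le C\eps$. Hence $\E(e^Y-1)_+\le C\eps$,
and
\begin{equation}\label{pref}
\P(Y\ge u)\le C\eps/(e^u-1)\qquad(u>0).
\end{equation}

\subsection{Most of a cluster is sparse}

\begin{lemma}[Regularity]\label{lem:reg}
There is $c_0=c_0(d,L)>0$ such that the following holds for each $\delta\in(0,1)$
and all $\Lambda\ge\Lambda(\delta)$. Let $\U$ be a union of cells, and let
$w(y)=\exp(-c_0\sqrt\eps\operatorname{dist}(y,\U))$. Let $p\in\{p_1,p_2\}$,
$D=\C_p(x)$ and $n\ge\eps^{-2}$. Outside an event of probability
$C\eps e^{-c\eps^2n}$, either $|D|<\eps^{-2}$, or $D$ has a sparse subset that
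contains all but $\delta w(D)+n/8$ points of $(D\cap\U)\setminus\Ov$.
\end{lemma}

\begin{proof}
Put $q'=p_c-\eps$. We explore $D$ one $q'$-cluster at a time, starting with that of
$x$. At each step we choose an untested edge $(u,y)$ from the explored set to its
complement, and test whether it is $p$-open. This has conditional probability at
most $C\eps$. If the edge is $p$-open, we add the $q'$-cluster $I$ of $y$. Given
the past, $I$ is stochastically dominated by the $q'$-cluster of $y$ in $\T$.

Along the way we build a sparse set $S$. Put $\Lambda'=\Lambda/(2\cdot4^d)$. Call
$z$ \emph{crowded by} $X$ if $|X\cap B(z,s)|>\Lambda's^{2d/3}$ for some dyadic
$s\le4\ell$. A point of the new cluster $I$ is \emph{lost} if it is crowded by $I$
or by the set $S$ built before $I$. The other points of $I$ are added to $S$ one by
one, unless this would violate the second condition in \eqref{sparse}. If
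$|D|\ge\eps^{-2}$, then $D\subset W$, so a point refused for this reason lies in
$\Ov$. The first condition in \eqref{sparse} also holds: the last point $z$ added
in $B(y,s)$ is not lost, and $B(y,s)\subset B(z,s')$ for a dyadic $s'\in[2s,4s)$.

We now bound the expected number of lost points of $I$. By the tree-graph bound and
\eqref{bubble}, the expected number crowded by $I$ is at most
\[
\sum_{s\le4\ell}\frac{\chi_\T(q')}{\Lambda's^{2d/3}}\sum_{|z|\le s}(\tau_{q'}*\tau_{q'})(z)
\le\frac C{\Lambda\eps}\sum_{s\le4\ell}\Big(s^{4-2d/3}+\frac{s^{d/3}}{\eps^2V}\Big)
\le\frac C{\Lambda\eps},
\]
where $s$ is dyadic. Here we used $d>6$ and $\ell^{d/3}=1/\eps$. Next let $X$ be
the set of all vertices crowded by $S$. The second condition in \eqref{sparse}
shows that, in every cell $P$,
\[
|X\cap P|\le\sum_{s\le4\ell}\frac{Cs^d\cdot\Gamma\eps|P|}{\Lambda's^{2d/3}}
\le\frac{C|P|}\Lambda.
\]
Thus $f_X(s)\le C\min\{s^d,\max(s,R_0)^d/\Lambda\}$. Splitting the sum in
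\eqref{pot} at $\sigma R_0$, with $\sigma=\Lambda^{-1/(d+2)}$, gives
\[
\E|I\cap X|\le\frac C\eps\Big(\sigma^2+\frac{\sigma^{-d}}\Lambda\Big)
\le\frac{C\Lambda^{-2/(d+2)}}\eps.
\]
Also $\E|I\cap\U|\le Cw(y)^4/\eps$ by Theorem~\ref{thm:known}(ii), if $c_0$ is
small. So the number $\xi$ of lost points in $I\cap\U$ satisfies
$\E\xi\le C\Lambda^{-1/(d+2)}w(y)^2/\eps$.

Let $\lambda=c\eps^2$. By Cauchy--Schwarz and \eqref{expmom},
\[
\E e^{\lambda\xi}-1\le\lambda(\E\xi)^{1/2}\big(\E|I|e^{2\lambda|I|}\big)^{1/2}
\le C\lambda\eps^{-1}\Lambda^{-1/(2d+4)}w(y).
\]
A test succeeds with probability at most $C\eps$, and $w(y)\le Cw(u)$. So for large
$\Lambda$, a test of $(u,y)$ contributes a factor of at most
$\exp(\lambda\delta w(u)/\Omega)$ to the conditional exponential moment. The first
cluster contributes at most $1+C\eps$. Each $u\in D$ is used in at most $\Omega$
tests. By optional stopping, the total number $\Xi$ of lost points in $\U$
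satisfies $\E\exp(\lambda\Xi-\lambda\delta w(D))\le1+C\eps$. Now apply
\eqref{pref}.
\end{proof}

\begin{cor}\label{cor:reg}
Given $\gamma$, the following hold when $\Lambda$ is large.
\begin{enumerate}
\item[(a)] Let $p\in\{p_1,p_2\}$, $D=\C_p(x)$ and $n\ge\eps^{-2}$. Outside an event
of probability $C\eps e^{-c\eps^2n}$, if $|D|\ge n$, then $D$ has a sparse subset
that misses at most $|D|/4$ points of $D\setminus\Ov$.
\item[(b)] Let $\U$ be a union of $j$ blocks. Outside an event of probability
$Ce^{-cN_0j}$, every $p_1$-cluster $D$ has a sparse subset that misses at most $jm$
points of $D\cap\U$.
\end{enumerate}
\end{cor}

\begin{proof}
For (a), take $\U=\T$ and $\delta=1/8$ in Lemma~\ref{lem:reg}.

For (b), note that $\eps|\U|\le2^djm/\gamma$. Apply \eqref{ld} to each of the at
most $2^{|\U|/R_0^d}$ unions of cells in $\U$. Since $N_0$ is large, this shows
that $|W\cap\Ov\cap\U|\le jm/2$ outside an event of probability $e^{-cN_0j}$. Next,
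$w(\T)\le C_1|\U|$ with $C_1=C_1(d,L)$. So \eqref{ld} gives
$w(W)\le C_1\Gamma2^djm/\gamma$ outside another such event. Choose $\delta$,
depending only on $\gamma$, $d$ and $L$, so that this implies
$\delta w(W)\le jm/4$.

On the complement of these two events, a cluster that violates (b) has more than
$jm$ points in $\U$. Each of these points witnesses the exceptional event of
Lemma~\ref{lem:reg} with $n=jm$. The expected number of such clusters is therefore
at most $(|\U|/jm)\,C\eps e^{-c\eps^2jm}\le Ce^{-cN_0j}$.
\end{proof}

\subsection{Clusters with large sparse subsets}
Let $H\subset\T$, and let $\G\subset H$ be a ghost set of intensity $h$. For
$D\subset H$ put
\[
\psi(D)=\sum_{(u,y)}\P_q(y\conn\G\text{ in }H\setminus D),
\]
where the sum runs over the edges with $u\in D$ and $y\in H\setminus D$. The proof
of the next lemma follows \cite[Proposition 2.1]{Htrans} and
\cite[Section 2]{DERST}.

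\begin{lemma}[Repulsion]\label{lem:rep}
If $p>q$ and $D$ is the $p$-cluster of $x$ in $H$, then
$\E\exp\big((p-q)\psi(D)-h(D)\big)\le1$.
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the set of vertices that are $q$-connected to $\G$ in $H$. If
$x\notin\mathcal K$, let $D'$ be the $p$-cluster of $x$ in $H\setminus\mathcal K$,
and let $\Psi$ be the number of edges between $D'$ and $\mathcal K$. Given $\G$,
$\mathcal K$ and $D'$, these edges have independent labels, uniform on $(q,1]$. The
cluster $D$ avoids $\G$ exactly when $x\notin\mathcal K$ and none of these edges is
$p$-open. Hence
\[
\E\big[e^{(p-q)\Psi};\,D\cap\G=\varnothing\big]\le1.
\]
Given $D$, the event $D\cap\G=\varnothing$ has probability $e^{-h(D)}$. Given also
this event, $D'=D$ and the configuration outside $D$ is unconditioned, so $\Psi$
has mean $\psi(D)$. Jensen's inequality finishes the proof.
\end{proof}

To bound $\psi$ from below we use the following consequence of the Bonferroni and
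tree-graph inequalities. If a ghost set contains $z$ with probability $a(z)$, then
\begin{equation}\label{bonf}
(\tau_qa)(y)-\tfrac12\chi_\T(q)\|\tau_qa\|_\infty^2\le\P_q(y\conn\G)\le(\tau_qa)(y).
\end{equation}
For a union of blocks $\U$, let $\U^+$ be the union of $\U$ and the adjacent
blocks.

\begin{lemma}[Growth]\label{lem:grow}
Let $\gamma$ be small, let $\U$ be a union of blocks, and let $n\ge\eps^{-2}/2$.
The probability that $D=\C_{p_1}(x)$ contains a thin set $S\subset\U^+$ with
$|S|\ge n$ and $|D\cap\U|\le2\cdot3^d|S|$ is at most $C\eps e^{-c\eps^2n}$.
\end{lemma}

\begin{proof}
Take $H=\T$ and $h=h_0\one_\U$, with $h_0=c_2\eta^2$. If $c_2$ is small, then
Lemma~\ref{lem:tau} and \eqref{bonf} give
\[
\P_q(z\conn\G)\ge ch_0/\eta-Ch_0^2/\eta^3\ge ch_0/\eta\qquad(z\in\U^+).
\]
For a thin set $S$ we have three bounds on $f_S(s)$. These are
$C\Lambda(s^{2d/3}+\eps s^d)$ for all $s$, $C\eps s^d$ for $s\ge R_0$, and
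$C\gamma\eps\max(s,R)^d$ for all $s$. In \eqref{pot}, use the first for
$s\le R_0$, the second for $R_0<s\le\sigma R$, and the third for the remaining $s$,
where $\sigma=\gamma^{1/(d+2)}$. By the choice of $\kappa$,
\[
\|\tau_q\one_S\|_\infty\le C\Lambda+\frac{C(\sigma^2+\gamma\sigma^{-d})}\kappa
\le\frac{C\gamma^{2/(d+2)}}\kappa .
\]
Fix sets $S\subset D$. A path from $S$ to $\G$ either ends in $D$ or leaves $D$ for
a last time. So BK gives
\[
\sum_{z\in S}\P_q(z\conn\G)\le\|\tau_q\one_S\|_\infty\big(h(D)+\psi(D)\big).
\]
We combine the three displays and use $p_1-q\ge\eps$. On the event in the lemma,
\[
Y:=(p_1-q)\psi(D)-h(D)\ge h_0\big(c\gamma^{-2/(d+2)}|S|-2|D\cap\U|\big).
\]
Fix $\gamma$ so small that $c\gamma^{-2/(d+2)}\ge4\cdot3^d+1$. Then $Y\ge h_0n$ on
this event. Now apply Lemma~\ref{lem:rep} and \eqref{pref}.
\end{proof}

\begin{lemma}[Absorption]\label{lem:abs}
Fix $A\subset\T$, $x\notin A$ and $n\ge\eps^{-2}/2$. Let $\P^A$ be the law
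conditioned on $A$ being a $p_1$-cluster. Let $E$ be the event that $\C_{p_2}(x)$
is disjoint from $A$ and contains a sparse set of at least $n$ points, all in
blocks where $A$ is rich. Then
\[
\P^A(E)\le Ce^{-c\eps^2n}\,\P^A\big(A\subset\C_{p_2}(x)\big).
\]
\end{lemma}

\begin{proof}
Let $H=\T\setminus A$, and let $\G$ be the set of vertices of $H$ joined to $A$ by
a $p_2$-open edge. Under $\P^A$ the labels inside $H$ are unconditioned, and $\G$
is a ghost set of intensity
\[
h(z)=\deg_A(z)\log\frac{1-p_1}{1-p_2}\ge\eps\deg_A(z),
\]
where $\deg_A(z)$ is the number of neighbors of $z$ in $A$. Let $D$ be the
$p_2$-cluster of $x$ in $H$, and put $Y=\frac12\big((p_2-q)\psi(D)+h(D)\big)\ge0$.
By Lemma~\ref{lem:rep} and Cauchy--Schwarz,
\[
\E^A[e^Y;D\cap\G=\varnothing]=\E^Ae^{Y-h(D)}\le1.
\]
Hence $\E^A[e^Y-1;D\cap\G=\varnothing]\le\P^A(A\subset\C_{p_2}(x))$. It remains to
prove the deterministic bound
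\begin{equation}\label{escape}
\psi(D)+h(D)\ge c\eps|S|
\end{equation}
for all $D\subset H$ and all sparse $S\subset D$ lying in blocks where $A$ is rich.

For this we use an auxiliary $q$-percolation on all of $\T$. Let $S_A\subset A$ be
a sparse set with $m$ points in each block where $A$ is rich. Let $\G^*$ contain
each point of $S_A$ independently with probability $c_3\eps$. We have
$\|\tau_q\one_{S_A}\|_\infty\le C$, and Lemma~\ref{lem:tau} gives
$\tau_q\one_{S_A}\ge c$ on $S$. For small $c_3$, \eqref{bonf} therefore gives
$\P_q(z\conn\G^*)\ge c\eps$ on $S$, and $\P_q(z\conn\G^*)\le\eps$ everywhere.
Decomposing at the last exit from $D$,
\[
c\eps|S|\le\sum_{z\in S}\P_q(z\conn\G^*)
\le\|\tau_q\one_S\|_\infty\sum_{(u,y):\,u\in D,\,y\notin D}
\P_q(y\conn\G^*\text{ in }\T\setminus D).
\]
The terms with $y\in A$ sum to at most $h(D)$. For $y\in H\setminus D$, condition
on the $q$-cluster $I$ of $y$ in $H\setminus D$. A path from $y$ to $\G^*$ in
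$\T\setminus D$ must leave $I$ for the last time through an edge into $A$. Its
conditional probability is thus at most $\min(1,h(I))\le2(1-e^{-h(I)})$. These
terms sum to at most $2\psi(D)$, and \eqref{escape} follows.
\end{proof}

\section{Proof of Theorems \ref{thm2} and \ref{thm3}}
Both theorems follow from the next proposition. We keep the notation of
Section~\ref{sec4}.

\begin{prop}[One cluster absorbs all large clusters]\label{prop}
There is an event $\Ev$, with $\P(\Ev)\to1$ as $\eps\to0$ and $N\to\infty$, on
which there is a $p_2$-cluster $\hat A$ with $|\hat A|\ge c\eps V$. Moreover, for
all $n\ge\eps^{-2}$,
\begin{equation}\label{main}
\E\big[\#\{x\notin\hat A:|\C_{p_2}(x)|\ge n\};\,\Ev\big]\le C\eps Ve^{-c\phi_\eps(n)}.
\end{equation}
\end{prop}

The \emph{frontier} of a set $A$ consists of the blocks in which $A$ is not rich
but which are adjacent to a block in which it is.

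\begin{lemma}[Frontiers are unlikely]\label{lem:front}
The probability that $j$ given blocks all belong to the frontier of one
$p_1$-cluster is at most $Ce^{-cN_0j}$.
\end{lemma}

\begin{proof}
Let $\U$ be the union of the blocks, and let $A$ be such a cluster. Every sparse
subset of $A$ has fewer than $jm$ points in $\U$. So $|A\cap\U|\le2jm$ outside the
exceptional event of Corollary~\ref{cor:reg}(b). On the other hand, $A$ is rich in
at least $3^{-d}j$ blocks of $\U^+$. It therefore contains a thin set
$S\subset\U^+$ with $|S|\ge3^{-d}jm$. Each point of $S$ witnesses the event of
Lemma~\ref{lem:grow} with $n=3^{-d}jm$. The expected number of such clusters is at
most $(|\U^+|/n)\,C\eps e^{-c\eps^2n}\le Ce^{-cN_0j}$.
\end{proof}

Let $k$ be the number of blocks along a side of $\T$. We lift the blocks
periodically and identify them with the sites of $\Z^d$, so that adjacency becomes
$*$-adjacency. A finite set of sites \emph{encloses} its own sites and those in the
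finite components of its complement. We use three standard facts.
\begin{itemize}
\item If a set meets every nearest-neighbor path between two sites, then so does
one of its $*$-components; see \cite{Tim}.
\item At most $C^b$ $*$-connected sets of size $b$ enclose a given site.
\item A $*$-connected set of size $b$ encloses at most $Cb^{d/(d-1)}$ sites, by the
Loomis--Whitney inequality.
\end{itemize}

A $*$-connected set of at most $k$ sites projects injectively to the torus. So
Lemma~\ref{lem:front} and a union bound give the following for any block $Q$.
Outside an event of probability $Ce^{-cN_0}$,
\begin{equation}\label{small}
\begin{gathered}
\text{each $*$-component of the lifted frontier of each $p_1$-cluster}\\
\text{has fewer than $k$ sites and does not enclose $Q$.}
\end{gathered}
\end{equation}
Every path of blocks from one in which a cluster is rich to one in which it is not
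meets the frontier. By the first fact, for any blocks $Q$ and $Q'$,
\begin{equation}\label{two}
\P(\text{some $p_1$-cluster is rich in $Q$ but not in $Q'$})\le Ce^{-cN_0}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop}]
\emph{Step 1: some $p_1$-cluster is rich in a given block $Q_0$.}
Let $\B_1$ be the union of $\Ov$ and the blocks $Q$ for which some $p_1$-cluster is
rich in $Q$ but not in $Q_0$. By \eqref{ld} and \eqref{two}, each cell $P$ lies in
$\B_1$ with probability at most $Ce^{-cN_0}$. By Lemma~\ref{lem:mom},
$\E|W\cap P|^2\le C(\eps|P|)^2$. Cauchy--Schwarz then gives
$\E|W\cap\B_1|\le C\eps Ve^{-cN_0}$.

Let $n=K\eps^{-2}$ with $K\ge1$ fixed. Suppose that no $p_1$-cluster is rich in
$Q_0$, and consider the $p_1$-clusters $D$ with $|D|\ge n$. Those with
$|D\cap\B_1|>|D|/4$ have total size at most $4|W\cap\B_1|$. Any other one either
violates the conclusion of Corollary~\ref{cor:reg}(a), or has a sparse subset of
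size at least $|D|/2$ outside $\B_1$. This subset is thin, since $D$ is rich only
in blocks contained in $\B_1$. By Lemma~\ref{lem:grow} with $\U=\T$,
\[
\E\big[Z_{\ge n}(p_1);\ \text{no $p_1$-cluster is rich in }Q_0\big]
\le C\eps V\big(e^{-cN_0}+e^{-cK}\big).
\]
By Lemmas~\ref{lem:mom} and \ref{lem:theta}, $Z_{\ge n}(p_1)\ge c\eps V$ with
probability tending to one, where $c$ does not depend on $K$. As $K$ is arbitrary,
some $p_1$-cluster is rich in $Q_0$ with probability tending to one.

\medskip\noindent
\emph{Step 2: the event $\Ev$.}
Let $A$ be the first such cluster in a fixed order, and let $\hat A$ be the
$p_2$-cluster containing it. Let $\Ev$ be the event that $A$ exists, that it is
rich in at least half of the blocks, that \eqref{small} holds for $Q_0$, and that
$|W|\le\Gamma\eps V$. By Step 1, \eqref{two}, \eqref{small} and \eqref{ld},
$\P(\Ev)\to1$. On $\Ev$ we have $|A|\ge c\eps V$.

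Let $\B$ be the union of $\Ov$ and the blocks in which $A$ is not rich. We split
the vertices counted in \eqref{main} according to how much of $D=\C_{p_2}(x)$ lies
in $\B$.

\medskip\noindent
\emph{Step 3: clusters with $|D\cap\B|\le|D|/4$.}
The vertices for which Corollary~\ref{cor:reg}(a) fails contribute at most
$C\eps Ve^{-c\eps^2n}$. For the others, $D$ has a sparse subset of at least $n/2$
points in blocks where $A$ is rich. Sum Lemma~\ref{lem:abs} over $x$, and over all
sets $A$ with $|A|\ge c\eps V$, weighted by the probability that $A$ is a
$p_1$-cluster. There are at most $|W|/(c\eps V)$ $p_1$-clusters of this size, and
the $p_2$-cluster of each lies in $W$. So these vertices contribute at most
\[
Ce^{-c\eps^2n}\,\E|W|^2/(\eps V)\le C\eps Ve^{-c\eps^2n}.
\]

\medskip\noindent
\emph{Step 4: clusters with $|D\cap\B|>|D|/4$.}
If $R_0=r$, there is a single cell, and $\B$ is empty on $\Ev$. So we may assume
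that $N_0\asymp\eps^{3-d/2}$ and $m\asymp\eps^{1-d/2}$. Put $\alpha=d/(d-1)$. For
$b=1,2,4,\dots$ we define two kinds of \emph{defect of order} $b$.
\begin{itemize}
\item A $*$-component of the frontier of $A$ whose number of blocks is in $[b,2b)$.
Its \emph{territory} is the union of the blocks it encloses, with $\Ov$ removed.
\item An overfull cell $P$ with $|W\cap P|/(\Gamma\eps|P|)\in[b,2b)$. Its territory
is $P$.
\end{itemize}
On $\Ev$ the territories cover $\B$, because the frontier separates each block in
which $A$ is not rich from $Q_0$. A territory of order $b$ contains at most
$Cmb^\alpha$ points of $W$, and it lies within distance $CRb$ of every vertex of
its defect. Represent each defect by one of its vertices. By Lemma~\ref{lem:front}
with the second fact above, or by \eqref{ld},
\begin{equation}\label{defects}
\P\big(\Ev,\ y_1,\dots,y_j\text{ represent $j$ defects of order $b$ of one kind}\big)
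\le Ce^{-cN_0bj}.
\end{equation}

Suppose now that $n\le|D|<2n$, and put $b_0=\max(1,n/m)^{1/\alpha}$. We claim that,
for some $b$ and some $j\ge1$, the cluster $D$ meets the territories of $j$ defects
of order $b$ of one kind, with
\begin{equation}\label{pigeon}
jb\ge cb_0\qquad\text{and}\qquad n\le Cjmb^2.
\end{equation}
If $D$ meets a territory of order $b\ge b_0$, take $j=1$. Otherwise
$n/m=b_0^\alpha$. Let $j_b$ count the territories of order $b$, of the more
numerous kind, that meet $D$. Since $|D\cap\B|>n/4$, we have
$\sum_{b<b_0}j_bb^\alpha\ge cb_0^\alpha$. The sum of
$b^{1-\alpha}+(b/b_0)^{\alpha-1}$ over dyadic $b<b_0$ is bounded. So some $b$
satisfies
\[
j_bb^\alpha\ge cb_0^\alpha\big(b^{1-\alpha}+(b/b_0)^{\alpha-1}\big).
\]
The second term gives the first inequality in \eqref{pigeon}, and the first term
gives the second.

A walk of at most $4n$ steps from $y_0=x$ visits all of $D$. Hence the
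representatives can be ordered so that
\[
\sum_{i=1}^j|y_i-y_{i-1}|\le Cn+CjRb\le Cjmb^2.
\]
There are at most $(Cmb^2)^{dj}$ such sequences. Since $\log m=o(N_0)$, this factor
is absorbed by \eqref{defects}. Summing over $b$ and $j$ gives
\[
\P\big(\Ev,\ n\le|D|<2n,\ |D\cap\B|>|D|/4\big)\le Ce^{-cN_0b_0}
\le C\eps\,e^{-c\phi_\eps(n)}.
\]
The last step uses $N_0b_0\ge c\max(N_0,\phi_\eps(n))$ and $e^{-cN_0}\le\eps$.
Finally, we sum over $n,2n,4n,\dots$ and over $x$. Together with Step 3 this proves
\eqref{main}.
\end{proof}

Replacing $\eps$ by $2\eps$ only changes constants, so we prove the upper bounds
and \eqref{lln} at $p=p_2$.

\begin{proof}[Proof of Theorem \ref{thm3}]
Fix $\eps$ so small that $\P(\Ev)\ge\frac12$ for all large $r$. Let
$\eps^{-2}\le n<n'$. By Lemma~\ref{lem:mom}, as $r\to\infty$,
\[
(Z_{\ge n}-Z_{\ge n'})/V\to\P_{\Z,p_2}(n\le|\C|<n')\qquad\text{in probability.}
\]
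On $\Ev$, and for large $r$, the vertices counted here lie outside $\hat A$. By
\eqref{main}, the limit is at most $C\eps e^{-c\phi_\eps(n)}$. Now let
$n'\to\infty$. Since $\phi_\eps(n)\ge(\eps^2n)^{(d-1)/d}$, we may replace the
prefactor $\eps$ by $n^{-1/2}$ after decreasing $c$. For $n<\eps^{-2}$, the upper
bound follows from \eqref{tail}.

For the lower bound, apply Lemma~\ref{lem:change} at $p_c$ to the event
$\{n\le|\C|\le Kn\}$. By \eqref{tail} and \eqref{window},
\begin{equation}\label{lower}
\P_{p_c+\eps}(n\le|\C|\le Kn)\ge cn^{-1/2}e^{-C\eps^2n}.
\end{equation}
This also holds on $\T$ when $n\le cV^{2/3}$. Summing \eqref{finite} over $n$ gives
the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
By \eqref{main} and Markov's inequality, the probability that $\Ev$ holds and that
some cluster other than $\hat A$ has size at least $n\ge\eps^{-2}$ is at most
$CNe^{-c\phi_\eps(n)}$. Let $n$ be the right-hand side of \eqref{second}, with $C$
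large. Then $c\phi_\eps(n)\ge2\log N$ and $n=o(\eps V)$. So with probability
tending to one, $\hat A=\Cmax$ and the upper bound in \eqref{second} holds.

Next let $n=K\eps^{-2}$ with $K\ge1$ fixed, so that $\phi_\eps(n)=K$ for small
$\eps$. By Lemma~\ref{lem:theta}, \eqref{unfold} and Theorem~\ref{thm3},
\[
\theta(p_2)-o(\eps)\le\E Z_{\ge n}/V\le\theta(p_2)+C\eps e^{-cK}.
\]
By Lemma~\ref{lem:mom}, the standard deviation of $Z_{\ge n}$ is $o(\eps V)$. By
\eqref{main},
\[
\E\big[\,\big|Z_{\ge n}-|\hat A|\big|;\,\Ev\big]\le C\eps Ve^{-cK}.
\]
Since $\theta(p_2)\asymp\eps$ and $K$ is arbitrary, \eqref{lln} follows.

Finally, let $p=p_c+\eps$ and $n=c\eps^{-2}\log N$ with $c$ small, and let $K$ be
the constant in \eqref{lower}. Then $n=o(V^{2/3})$. By \eqref{lower}, the expected
number of vertices in clusters with size in $[n,Kn]$ is at least $\eps VN^{-1/4}$.
By Lemma~\ref{lem:mom} and \eqref{tail}, its standard deviation is at most
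$C\eps V(\log N/N)^{1/2}$. Hence, with probability tending to one, there are at
least $cN^{3/4}/\log N$ such clusters. This proves the lower bound in
\eqref{second}.
\end{proof}

\end{document}
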